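\documentclass[10pt]{amsart}
\usepackage{amsmath, amsfonts, amsthm, amssymb, fullpage, enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\G{\mathcal{G}}
\def\one{\mathbf{1}}
\def\Nm{\operatorname{Nm}}
\def\lcm{\operatorname{lcm}}

\begin{document}
\title{S\'ark\"ozy's Theorem for Norm Forms: The Exact Exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11B30}

\begin{abstract}
We determine the exponent in S\'ark\"ozy's problem for the norms from a large class of number fields, including every non-Galois cubic field and every field of degree at least $31$ with symmetric Galois group. If the degree is $k$, the largest subset of $\{1,\dots,N\}$ in which no two elements differ by the norm of an ideal has size $N^{1-1/k+o(1)}$. For instance, the answer for the polynomial $x^3+2y^3+4z^3-6xyz$ is $N^{2/3+o(1)}$. The same argument lowers the best known exponent for sums of two squares from $7/8$ to $2/3$.
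\end{abstract}
\maketitle
\setlength{\parskip}{5pt}

\section{Introduction}

\subsection{Background}
Given $S\subseteq\N$, call a set of integers \textit{$S$-free} if no two of its elements differ by a member of $S$, and let $D(S,N)$ be the size of the largest $S$-free subset of $\{1,\dots,N\}$. For an integer polynomial $h$, we write $D(h,N)$ when $S$ is the set of nonzero values of $|h|$.

Furstenberg \cite{Furst} and S\'ark\"ozy \cite{Sark} proved that $D(x^2,N)=o(N)$, and the central problem since then has been to find the true size of such functions. The bound for squares was improved in \cite{PSS}, \cite{BM}, and \cite{GS}, and Green \cite{Green} obtained a power saving for shifted primes. Rice \cite{Rice} gave a quantitative bound for differences $h(p)$, $p$ prime, whenever $h$ is \textit{$\mathcal P$-intersective}, meaning that it has a unit root to every modulus. In one variable, power savings have recently been obtained in full generality.

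\begin{thmA}[OpenAI, \cite{OA1}, \cite{OA2}]
If $h\in\Z[x]$ has degree at least $2$ and a root to every modulus, then $D(h,N)\ll N^{1-c}$ for some $c>0$. The same holds for differences $h(p)$ if $h$ is $\mathcal P$-intersective.
\end{thmA}

The saving obtained for squares is extremely small, while the constructions of Ruzsa \cite{Ruzsa} and Krachun \cite{Kra} have exponents near $3/4$. Polynomials in several variables were studied by Rice \cite{RiceB} and by Doyle and Rice \cite{DR}, and Ruzsa's use of digits extends to them as follows.

\begin{thmB}[Younis, \cite{You}]
If $h$ is a form of degree $k\geq2$ with no nontrivial zero modulo some prime, then $D(h,N)\gg N^{1-1/k}$.
\end{thmB}

The standard examples of such forms are the norm forms of number fields. For the simplest one, the best upper bound to date is the following.

\begin{thmC}[Fan, Lott, \cite{FL}]
For every $\epsilon>0$ we have $D(x^2+y^2,N)\ll N^{7/8+\epsilon}$.
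\end{thmC}

In each of these problems, the upper and lower bounds differ by a power of $N$.

\subsection{Main result of this paper}
We close this gap for three families of number fields. Let $S_K$ denote the set of norms of nonzero integral ideals of a number field $K$.

\begin{theorem}\label{main}
Suppose $K$ has degree $k\geq3$ and one of the following holds:
\begin{enumerate}[\upshape(i)]
\item $k=3$ and $K$ is not Galois over $\Q$;
\item $K$ is a real subfield of $\Q(e^{2\pi i/\ell})$ for a prime $\ell\leq2^k$;
\item $k\geq31$ and the normal closure of $K$ has the full symmetric group on $k$ letters as its Galois group.
\end{enumerate}
Then for every $\epsilon>0$,
\[N^{1-1/k}\ll D(S_K,N)\ll N^{1-1/k+\epsilon},\]
with implied constants depending only on $K$ and $\epsilon$.
\end{theorem}

The lower bound is the construction behind Theorem B. By Chebotarev's theorem, some prime $p$ is inert in $K$, so the exponent of $p$ in any norm is a multiple of $k$. Hence the integers whose base $p$ digits vanish in positions $0,k,2k,\dots$ form an $S_K$-free set. Theorem \ref{main} says that no other construction has a larger exponent.

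\subsection{Additional Results}
Let $h_K$ be the norm form attached to an integral basis of $K$.

\begin{theorem}\label{forms}
Let $K$ be as in Theorem \ref{main}. Suppose that $K$ has class number one, or is of type \textup{(ii)}, or is of type \textup{(iii)} with squarefree discriminant. Then $D(h_K,N)=N^{1-1/k+o(1)}$. In particular,
\[D(x^3+2y^3+4z^3-6xyz,N)=N^{2/3+o(1)}.\]
\end{theorem}

As far as we know, the exponent had not been determined for any polynomial whose values are constrained at infinitely many primes. In degree $2$ we do not reach the lower bound $N^{1/2}$, but we improve Theorem C.

\begin{theorem}\label{two}
For every $\epsilon>0$ we have $D(x^2+y^2,N)\ll N^{2/3+\epsilon}$.
\end{theorem}

\begin{rem}
To get a sharp exponent we can afford no loss in passing to subprogressions. A nearly extremal set is then only known to put at most a proportion $p^{-\kappa}$ of its elements in each class modulo $p$, with $\kappa$ arbitrarily small, and we must find two elements that are incongruent modulo many primes at once. This resembles the spread lemma of Alweiss, Lovett, Wu, and Zhang \cite{ALWZ}.

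From \cite{OA1} we take the idea of comparing across scales a reflection positive norm of a signed truncation of the set, in place of its size. Our norm, which is built from a Gaussian field on a cube and costs nothing in the exponent, appears to be new. Lemma \ref{energy} uses sums of rationals in the manner of \cite{PSS}, \cite{BM}, and \cite{GS}, and truncated Ramanujan expansions were used for shifted primes in \cite{Green}.
\end{rem}

\section{Preliminaries}\label{prelim}

We refer to $K=\Q(i)$ as case (iv). Fix $K$ from one of the four cases, and put $S=S_K$ and $\theta_0=\max\{2/3,1-1/k\}$. Theorems \ref{main} and \ref{two} follow from the next statement. Theorem \ref{forms} is deduced in Appendix \ref{B}.

\begin{theorem}\label{upper}
The exponent $\theta=\limsup_{N\to\infty}\log D(S,N)/\log N$ is at most $\theta_0$.
\end{theorem}

We suppose instead that $\kappa=\theta-\theta_0>0$, and let $N\to\infty$ along a sequence with $D(S,N)=N^{\theta+o(1)}$. We write $U\lesssim U'$ for $|U|\leq N^{o(1)}U'$, uniformly in everything except $K$ and constants fixed independently of $N$. Set
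\[c=\kappa^2/40,\qquad Q_0=N^{1/(6k+12)},\qquad R=Q_0^{c/4}.\]
We write $e(x)=e^{2\pi ix}$ and $\widehat f(\alpha)=\sum_nf(n)e(-\alpha n)$, with the same sign convention for other Fourier transforms. A sum $\sum_a^*$ runs over reduced residues modulo $q$, and $c_q(n)=\sum_a^*e(an/q)$, so that $|c_q(n)|\leq(q,n)$. The divisor bound is used without comment.

\subsection{Rescaling and an Energy Estimate}
The set $S$ is closed under multiplication and contains all $k$th powers. Thus if $B$ is $S$-free and $s\in S$, then $\{x:sx+a\in B\}$ is $S$-free. If $B$ lies in an interval of length $X\in[1,N]$, it follows that
\begin{equation}\label{spread}
|B\cap(a+q\Z)|\lesssim X^\theta q^{-\kappa}\qquad(1\leq q\leq X).
\end{equation}
Indeed, for $q\leq X^{1/k}$ we split into classes modulo $q^k$ and get $\lesssim q^{k-1}(X/q^k)^\theta$. For larger $q$, the trivial bound $2X^{1-1/k}$ suffices. In Section \ref{M} we deduce the following.

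\begin{lemma}[Energy Estimate]\label{energy}
Suppose $B$ is an $S$-free subset of an interval of length $X\in[\sqrt N,N]$, and $|f|\leq1_B$. Then for $1\leq Q\leq X^{1/3}$,
\[\sum_{Q\leq q<2Q}\ \sideset{}{^*}\sum_a|\widehat f(a/q)|^2\lesssim Q^{1-8c}X^{2\theta}.\]
\end{lemma}

\begin{definition}
For a function $F$ on $\Z$, let
\[\|F\|_*=N^{-2\theta}\sup\Big|\sum_{x,y}f(x)f'(y)F(x-y)\Big|,\]
the supremum being over all $S$-free sets $B$ in an interval of length $N$ and all $|f|,|f'|\leq1_B$.
\end{definition}

This seminorm vanishes on functions supported on $S$, and it is unchanged when $F$ is multiplied by $e(\beta n)$. By Fourier expansion, it grows by a factor $\lesssim1$ when $F$ is restricted to an interval, a residue class, or the integers coprime to some $d\leq N$. Lemma \ref{energy} and Cauchy-Schwarz give
\begin{equation}\label{tail}
\Big\|\sum_{Y<q\leq N^{1/3}}\ \sideset{}{^*}\sum_aF_{a/q}\,e(an/q)\Big\|_*\lesssim Y^{-c}\qquad\text{if } Y\geq 1\text{ and }F_{a/q}\lesssim1/q.
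\end{equation}

\subsection{Exponential Sums over Norms}
We attach to $K$ a Dirichlet character $\chi$ modulo $q_0$. In cases (i) and (iii), $q_0=1$. In case (ii), $q_0=\ell$ and $\chi$ has order $k$; it is even since $K$ is real. In case (iv), $\chi$ is the nontrivial character modulo $4$. Any prime dividing $q_0$ lies in $S$, and $\chi(n)=1$ for all $n\in S$ coprime to $q_0$.

Let $r(n)$ be the number of ideals of norm $n$ if $(n,q_0)=1$, and $0$ otherwise. Define a probability measure $\sigma=\prod_p\sigma_p$ on $\prod_p\Z_p$ as follows. If $p\mid q_0$, then $\sigma_p$ is uniform on $\{\chi=1\}$. Otherwise $\sigma_p$ is uniform on each set $p^j\Z_p^\times$, and gives it mass $s_pr(p^j)p^{-j}$, where $s_p=\prod_{\mathfrak p\mid p}(1-1/\Nm\mathfrak p)\geq2^{-k}$. Since $r(p^j)\leq(j+1)^k$, we have
\begin{equation}\label{sigma}
\widehat\sigma(a/q)\ll q^{-1+\epsilon}\qquad\text{for }(a,q)=1.
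\end{equation}
Fix a smooth $w$ supported on $[1/2,2]$ with $\sum_{j\geq0}w(x/2^j)=1$ for $x\geq1$, and put
\[H_X(\alpha)=\min_{a/q\in\Q}q(1+X|\alpha-a/q|).\]

\begin{lemma}\label{weights}
For each $X\geq1$ there is a function $\nu_X$ supported on $S\cap[X/2,2X]$ such that, for all real $\alpha,\beta$ and $(a,q)=1$,
\begin{align}
\widehat{\nu_X}(a/q+\beta)&=\widehat\sigma(a/q)X\widehat w(X\beta)+O\big(X^{2/3}q^k(1+X|\beta|)^k\big),\label{maj}\\
\widehat{\nu_X}(\alpha)&\ll X^\epsilon\big(X/H_X(\alpha)+X^{\theta_0}\big).\label{min}
\end{align}
\end{lemma}

The proof is in Appendix \ref{A}. It is the only place where we need $k\geq31$ in case (iii).

\subsection{A Model for the Primes}
Let
\[\Lambda_{d,Y}(n)=\sum_{\substack{q\leq Y\\(q,d)=1}}\frac{\mu(q)}{\phi(q)}c_q(n).\]
Lemma \ref{weights} enters the main argument only through the following consequence, proved in Section \ref{M}. It says that the differences of an $S$-free set also avoid this model for the primes.

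\begin{lemma}\label{model}
If $d\leq R$ is squarefree and divisible by every prime dividing $q_0$, then
\[\big\|1_{n>0}\,1_{(n,d)=1}\,1_{\chi(n)=1}\,\Lambda_{d,R}\big\|_*\lesssim(R/d)^{-c}.\]
\end{lemma}

\section{A Random Sieve: Deducing Theorem \ref{upper}}

For each prime we choose a random set of residues, and we form a truncated count $\Phi_B$ of the elements of $B$ lying in all the chosen sets. Lemma \ref{model} will show that $\Phi_B$ is rarely large for two choices that are disjoint at every prime. For a suitably extremal $B$, we will show the opposite.

Fix $t=\lceil10/c\rceil$, let $V=\{-1,1\}^t$, and fix $n_0>q_0$ sufficiently large in terms of $K$ and $\kappa$. Call a prime $p\leq R$ \textit{small} if $p<n_0$, and \textit{large} otherwise.

\subsection{Labels and Related Definitions}
From now on every $S$-free set $B$ comes with a half-open real interval $I\supseteq B$, whose length we call $X$.

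\begin{definition}
To each prime $p\leq R$ we attach a set of \textit{labels} $\Omega_p$, a subset $C_p$, and an integer $M_p$. Below, sums run over $0\leq i<j$, where $j$ is the least positive integer making $|C_p|\geq n_0$.
\begin{enumerate}[(a)]
\item If $p\nmid q_0$, then $\Omega_p=\Z/p^{k(j-1)+1}\Z$, $C_p=\{\sum a_ip^{ki}:0\leq a_i<p\}$, and $M_p=p^{kj}$.
\item If $p=\ell$ in case (ii), then $\Omega_p=\Z/\ell^j\Z$, $C_p=\{\sum a_i\ell^i:a_i\in\{0,1\}\}$, and $M_p=\ell^j$.
\item If $p=2$ in case (iv), then $\Omega_p=\Z/4^j\Z\times\{0,\dots,2^j-1\}$, $C_p=\{(\sum a_i4^i,\sum a_i2^{j-1-i}):a_i\in\{0,1\}\}$, and $M_p=8^j$.
\end{enumerate}
The label of an integer $x\in I$ is its residue class. In (c) we also cut $I$ into $2^j$ equal intervals, numbered from left to right, and record the one containing $x$. Let $U_p$ be the group of invertible affine maps $z\mapsto az+b$ of the residue coordinate, restricted to $\chi(a)=1$ when $p\mid q_0$.
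\end{definition}

Write $m_p=|\Omega_p|$ and $n_p=|C_p|$. For large $p$ we simply have $\Omega_p=C_p=\Z/p\Z$. In all cases, using $\ell\leq2^k$ in (b),
\begin{equation}\label{clique}
n_p\geq M_p^{1-\theta_0}\qquad\text{and}\qquad\max\{p,n_0\}\leq n_p\leq m_p\leq M_p\leq n_p^{k+1}.
\end{equation}
We need two further properties.
\begin{enumerate}[(L1)]
\item The integers of $I$ with a given label at $p$ split into $M_p/m_p$ sets of the form $\{sx+a:x\in I'\cap\Z\}$, where $s\in S$ and $I'$ has length $X/M_p$. At any other prime $p'$, a fixed element of $U_{p'}$ carries the label of $x\in I'$ to that of $sx+a\in I$.
\item Suppose that at every small $p$, the labels of $x,y\in I$ are distinct elements of $u_p(C_p)$ for some $u_p\in U_p$. Then $|x-y|=sn$, where $s\in S$ is a bounded product of small primes, $n$ has no small prime factor, and $\chi(n)=1$.
\end{enumerate}
For (L1), take $s=p^{kj}$, $\ell^j$, or $4^j$, respectively. For (L2), consider the first digit $a_i$ at which the two elements of $C_p$ differ. In (a), $p^{ki}$ exactly divides $x-y$. In (b), $x-y=\ell^in'$ with $\chi(\pm n')=1$. In (c), the point with $a_i=1$ lies in the later interval, so $|x-y|=4^in'$ with $n'\equiv1\bmod4$.

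\begin{definition}
Independently for each $p\leq R$, choose $u_p\in U_p$ uniformly, and choose a vector $G_p=(G_{p,i})_{i\in C_p}$ of independent centered Gaussians of variance $t+1$. Let $J_p\subseteq C_p$ index the $b_p=\lceil n_p^{1-c}\rceil$ largest coordinates of $G_p$, and put
\[\psi_p=\frac{m_p}{b_p}1_{u_p(J_p)}.\]
Then $\E\psi_p(z)=1$ for every label $z$. Viewing $\psi_p$ as a function on the integers of $I$, we define for $1\leq Y\leq R$
\[\Phi_B^Y=\sum_{x\in B}\ \prod_{p\text{ small}}\psi_p(x)\sideset{}{^\flat}\sum_{q\leq Y}\ \prod_{p\mid q}(\psi_p(x)-1),\]
where $\flat$ restricts a sum to products of distinct large primes. We write $\Phi_B=\Phi_B^R$, and note that $\E\Phi_B=|B|$.
\end{definition}

\subsection{The Cube Norm}
Let $g_0,\dots,g_t$ be independent arrays of independent standard Gaussians, indexed by the pairs $(p,i)$. For $v\in V$ put
\[G(v)=g_0+v_1g_1+\cdots+v_tg_t.\]
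Each $G(v)$ has the law of $G=(G_p)_p$. For a bounded function $F$ of $(u,G)$, write $F(v)=F(u,G(v))$, with the same $u=(u_p)_p$ at every vertex, and define
\[\|F\|_\square=\Big(\E\prod_{v\in V}|F(v)|\Big)^{1/|V|}.\]
Let $\E_p$ denote averaging over $u_p$ and $G_p$.

\begin{proposition}\label{cube}
The functional $\|\cdot\|_\square$ satisfies the triangle inequality, and
\[|\E F|\leq\|F\|_\square\leq\|F\|_{L^{|V|}},\qquad\|\E_pF\|_\square\leq\|F\|_\square.\]
If finitely many functions $F_z$ do not depend on $(u_p,G_p)$, and $\zeta$ is an index depending only on $(u_p,G_p)$, then $\|F_\zeta\|_\square\leq\max_z\|F_z\|_\square$.
\end{proposition}

\begin{proof}
Fix $1\leq j\leq t$, and condition on $u$ and on all the arrays except $g_0$ and $g_j$. The arrays $g_0+g_j$ and $g_0-g_j$ are independent and identically distributed, so the faces $v_j=1$ and $v_j=-1$ become independent copies of each other. By Cauchy-Schwarz, $\E\prod_v|F_v(v)|$ is at most the geometric mean of the two expressions in which the functions on one face are copied to the other. Doing this for $j=1,\dots,t$, as for the Gowers norms, gives
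\begin{equation}\label{gcs}
\E\prod_v|F_v(v)|\leq\prod_v\|F_v\|_\square.
\end{equation}
The triangle inequality follows by expanding. Placing $F$ at one vertex and $\bar F=\E_p|F|$ at the others gives $\|\bar F\|_\square^{|V|}\leq\|F\|_\square\|\bar F\|_\square^{|V|-1}$. Thus $\E_p$ is a contraction, and averaging at every prime gives $|\E F|\leq\|F\|_\square$. The upper bound is H\"older's inequality. For the last claim, condition on all the variables at $p$ and apply (\ref{gcs}).
\end{proof}

The point of this construction is that opposite vertices are almost perfectly anticorrelated. Let $\one=(1,\dots,1)$, and let $\G$ be the event that $J_p(\one)\cap J_p(-\one)=\emptyset$ for every $p\leq R$.

Put $\lambda_p=\sqrt{8\log n_p}$, and let $E_{p,i}$ be the event that the $(p,i)$ entry of $g_0$ exceeds $\lambda_p$. Let $E'_p$ be the event that $G_p(\one)$ or $G_p(-\one)$ has fewer than $b_p$ coordinates exceeding $\lambda_p$. Each coordinate does so with probability $n_p^{-4/(t+1)+o(1)}\geq n_p^{-c/2}$. The identity $G(\one)+G(-\one)=2g_0$ and Chernoff's inequality therefore give
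\begin{equation}\label{bad}
\G^{\mathsf c}\subseteq\bigcup_{p,i}E_{p,i}\cup\bigcup_pE'_p,\qquad\P(E_{p,i})\leq n_p^{-4},\qquad\P(E'_p)\leq2e^{-\sqrt{n_p}}.
\end{equation}
In particular $\P(\G)\geq1/2$.

\subsection{Proof of Theorem \ref{upper}}
In the next three lemmas, $B$ denotes an $S$-free set in an interval of length $X\in[\sqrt N,N]$.

\begin{lemma}[Moments]\label{moments}
For fixed $s\geq2$ and all $1\leq Y\leq R$, we have $\|\Phi_B^Y\|_{L^s}\lesssim X^\theta$ and $\|\Phi_B-\Phi_B^Y\|_{L^s}\lesssim Y^{-c}X^\theta$.
\end{lemma}

\begin{lemma}\label{low}
For some $B$, we have $\|\Phi_B(\one)\Phi_B(-\one)1_\G\|_{L^2}\gtrsim N^{2\theta}$.
\end{lemma}

\begin{lemma}\label{high}
For every $B$, we have $\|\Phi_B(\one)\Phi_B(-\one)1_\G\|_{L^2}\lesssim R^{-c^2/10}N^{2\theta}$.
\end{lemma}

Since $R$ is a fixed positive power of $N$, Lemmas \ref{low} and \ref{high} contradict each other for large $N$. Hence $\theta\leq\theta_0$. \qed

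\section{Extremal Sets and Disjoint Sieves: Deducing Lemmas \ref{moments}, \ref{low}, and \ref{high}}

\subsection{Proof of Lemma \ref{moments}}
Let $p$ be large and let $(a_z)_{z\bmod p}$ be real numbers with mean $\bar a$. Then $\sum_za_z(\psi_p(z)-1)$ is $p/b_p$ times the sum of $a_z-\bar a$ over a uniformly random set of size $b_p$. Sampling with replacement can only increase its $L^s$ norm \cite[Theorem 4]{Hoe}, so Rosenthal's inequality bounds this norm by $O_s\big(p^c(\sum a_z^2)^{1/2}\big)$.

We also use Rio's inequality \cite[Proposition 2.1]{Rio}: if $\E(F'\mid F)=0$, then $\|F+F'\|_{L^s}^2\leq\|F\|_{L^s}^2+(s-1)\|F'\|_{L^s}^2$. Together with Minkowski's inequality, these show that if $F$ and the $F_z$ do not depend on the variables at $p$, then
\[\Big\|F+\sum_z(\psi_p(z)-1)F_z\Big\|_{L^s}^2\leq\|F\|_{L^s}^2+O_s(p^{2c})\sum_z\|F_z\|_{L^s}^2.\]
Induction on the number of primes now gives, for any real functions $f_q$,
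\begin{equation}\label{hyper}
\Big\|\sideset{}{^\flat}\sum_{q\leq R}\ \sum_{z\bmod q}f_q(z)\prod_{p\mid q}(\psi_p(z)-1)\Big\|_{L^s}^2\lesssim\sideset{}{^\flat}\sum_{q\leq R}q^{2c}\sum_{z\bmod q}f_q(z)^2.
\end{equation}

Condition on the small primes, and let $f=1_B\prod_{p\text{ small}}\psi_p$, which is $O(1)$. The product $\prod_{p\mid q}(\psi_p-1)$ contains only frequencies of exact denominator $q$. So the $q$th term of $\Phi_B$ has the form in (\ref{hyper}), with
\[f_q(z)=\frac1q\sideset{}{^*}\sum_a\widehat f(a/q)e(az/q),\qquad\sum_zf_q(z)^2=\frac1q\sideset{}{^*}\sum_a|\widehat f(a/q)|^2.\]
By Lemma \ref{energy}, the range $Q\leq q<2Q$ contributes $\lesssim Q^{-6c}X^{2\theta}$ to the right side of (\ref{hyper}). Both claims follow. \qed

\subsection{Proof of Lemma \ref{low}}
Put $\theta'=\theta-\kappa/2$, and let $\mathcal M$ be the supremum of $\|\Phi_B\|_\square/X^{\theta'}$ over all $S$-free $B$ with $X\in[\sqrt N,N]$. It is finite by Lemma \ref{moments}. Since $\|\Phi_B\|_\square\geq|B|$, we have $\mathcal M\gtrsim N^{\kappa/2}$.

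Choose $B$ so that $\Phi=\Phi_B$ satisfies $\|\Phi\|_\square\geq\mathcal MX^{\theta'}/2$. As $\|\Phi\|_\square\lesssim X^\theta$, we get
\begin{equation}\label{big}
X\gtrsim N\qquad\text{and}\qquad\|\Phi\|_\square\gtrsim N^\theta.
\end{equation}

We first show that no single label has much influence on $\Phi$. Fix $p$, and let $B_z$ be the part of $B$ with label $z\in\Omega_p$. Put $Y=R$ if $p$ is small and $Y=R/p$ if $p$ is large. Then
\begin{equation}\label{linear}
\Phi=\E_p\Phi+\sum_{z\in\Omega_p}(\psi_p(z)-1)L_z,\qquad L_z=\E_p\Phi_{B_z}^Y.
\end{equation}
Let $X'=X/M_p$. Since $M_p\ll R^k$, (\ref{big}) gives $X'\geq\sqrt N$. We claim that every $S$-free $B'$ in an interval of length $X'$ satisfies
\[\|\Phi_{B'}^Y\|_\square\leq2\mathcal MX'^{\theta'}.\]
If $p\leq\sqrt R$, this follows from the definition of $\mathcal M$, because Lemma \ref{moments} gives $\|\Phi_{B'}-\Phi_{B'}^Y\|_\square\lesssim R^{-c/2}X'^\theta\lesssim R^{-c/2}\mathcal MX'^{\theta'}$. If $p>\sqrt R$, then $X'\leq N/\sqrt R$, and the same lemma gives $\|\Phi_{B'}^Y\|_\square\lesssim X'^\theta\lesssim R^{-\kappa/4}\mathcal MX'^{\theta'}$.

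Split $B_z$ into $M_p/m_p$ pieces by (L1), and rescale each to a set $B'$. The law of each $u_{p'}$ is invariant under $U_{p'}$, so the contribution of a piece to $L_z$ has the same cube norm as $\E_p\Phi_{B'}^Y$. Proposition \ref{cube} and (\ref{clique}) now give
\begin{equation}\label{influence}
\frac{m_p}{b_p}\|L_z\|_\square\leq\frac{4M_p^{1-\theta'}}{b_p}\|\Phi\|_\square\leq4n_p^{c-\kappa/2}\|\Phi\|_\square\leq\|\Phi\|_\square.
\end{equation}

Next we show that the events in (\ref{bad}) remain unlikely after weighting by $\prod_v|\Phi(v)|$. Fix $i\in C_p$. Among the indices other than $i$, let $J$ consist of those with the $b_p-1$ largest coordinates of $G_p$, and let $i'$ be the next one. Almost surely $J_p$ is $J\cup\{i\}$ or $J\cup\{i'\}$. Let $F$ be the larger of the two corresponding values of $|\Phi|$. Then $F$ does not depend on $G_{p,i}$, and by (\ref{linear}),
\[|\Phi|\leq F\leq|\Phi|+\frac{m_p}{b_p}\big(|L_{u_p(i)}|+|L_{u_p(i')}|\big).\]
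Proposition \ref{cube} and (\ref{influence}) give $\|F\|_\square\leq3\|\Phi\|_\square$. Since $\prod_vF(v)$ is independent of $E_{p,i}$,
\[\E\,1_{E_{p,i}}\prod_v|\Phi(v)|\leq n_p^{-4}\big(3\|\Phi\|_\square\big)^{|V|}.\]
Similarly, $|\Phi|\leq|\E_p\Phi|+(m_p/b_p)\sum_z|L_z|$. The right side does not involve the variables at $p$, and has cube norm at most $(m_p+1)\|\Phi\|_\square$. Hence
\[\E\,1_{\G^{\mathsf c}}\prod_v|\Phi(v)|\leq\|\Phi\|_\square^{|V|}\sum_p\Big(3^{|V|}n_p^{-3}+2(m_p+1)^{|V|}e^{-\sqrt{n_p}}\Big)\leq\frac12\|\Phi\|_\square^{|V|},\]
by (\ref{clique}) and the choice of $n_0$. Finally, H\"older's inequality gives
\[\frac12\|\Phi\|_\square^{|V|}\leq\E\,1_\G\prod_v|\Phi(v)|\leq\|\Phi(\one)\Phi(-\one)1_\G\|_{L^2}\,\|\Phi\|_{L^{2|V|}}^{|V|-2},\]
and the lemma follows from (\ref{big}) and Lemma \ref{moments}. \qed

\subsection{Proof of Lemma \ref{high}}
We condition on $\G$, which leaves the different primes independent. Write $\psi_p$ and $\psi'_p$ for the weights at $\one$ and $-\one$, and let $\Psi=\Phi_B(\one)\Phi_B(-\one)$. For large $p$, symmetry shows that the supports of $\psi_p$ and $\psi_p'$ form a uniformly random pair of disjoint sets of size $b_p$. Both weights therefore have mean $1$, and
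\[\E(\psi_p(x)-1)(\psi'_p(y)-1)=\frac p{p-1}1_{p\nmid x-y}-1=\frac{\mu(p)}{\phi(p)}c_p(x-y).\]

Let $P$ be the product of the small primes, and let $d\leq Y=R^{c/5}$ be a product of distinct large primes. The conditional expectation of $\Psi$ given the variables at the primes dividing $Pd$ is
\[\Psi_d=\sum_{q_1,q_2\mid d}\ \sum_{x,y\in B}\ \prod_{p\mid P}\psi_p(x)\psi'_p(y)\prod_{p\mid q_1}(\psi_p(x)-1)\prod_{p\mid q_2}(\psi'_p(y)-1)\,\Lambda_{Pd,R/\max\{q_1,q_2\}}(x-y).\]
By (\ref{tail}), we may replace every truncation level by $R$ at a total cost $\lesssim d^3R^{-c}N^{2\theta}$. What remains is
\[\sum_{x,y\in B}\ \prod_{p\mid Pd}\psi_p(x)\psi'_p(y)\,\Lambda_{Pd,R}(x-y).\]
By (L2) and disjointness, every nonzero term has $|x-y|=sn$ with $s\in S$ bounded, $(n,Pd)=1$, $\chi(n)=1$, and $\Lambda_{Pd,R}(x-y)=\Lambda_{Pd,R}(n)$. Fix $s$, the sign of $x-y$, and the class of $x$ modulo $s$. Rescaling and applying Lemma \ref{model}, we conclude that
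\[\Psi_d\lesssim d^3R^{-c}N^{2\theta}.\]

Let $\mathcal V$ be the span of those functions that depend only on the primes dividing $Pd$, for some $d\leq Y$. By independence, the orthogonal projection of $\Psi$ onto $\mathcal V$ is
\[\sideset{}{^\flat}\sum_{d\leq Y}\ \sum_{d'\mid d}\mu(d/d')\Psi_{d'}\lesssim Y^4R^{-c}N^{2\theta}=R^{-c/5}N^{2\theta}.\]
On the other hand, $\Phi_B^{\sqrt Y}(\one)\Phi_B^{\sqrt Y}(-\one)$ lies in $\mathcal V$. By Lemma \ref{moments} with $s=4$ and the bound $\P(\G)\geq1/2$, its $L^2$ distance from $\Psi$ is $\lesssim Y^{-c/2}N^{2\theta}=R^{-c^2/10}N^{2\theta}$. These two estimates prove the lemma. \qed

\section{Energy and Sieve Estimates: Proof of Lemmas \ref{energy} and \ref{model}}\label{M}

\subsection{Proof of Lemma \ref{energy}}
Replace $f$ by $X^{-\theta}f$, so that $\sum|f|\lesssim1$ and $\sum|f|^2\lesssim X^{-\theta}$. Call the sum to be estimated $\mathcal E$. Trivially $\mathcal E\lesssim Q^2$, so it is enough to treat $Q\geq N^\epsilon$ for each fixed $\epsilon>0$. There is then a bounded power of two $m\geq2$ with $X^{1/3}<Q^m\leq X^{2/3}$.

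For $Q\leq q<2Q$ put
\[T_q(x)=\frac1q\sum_yf(y)c_q(x-y)=\frac1q\sideset{}{^*}\sum_a\widehat f(a/q)e(ax/q).\]
We have $\mathcal E/2Q\leq\sum_x\overline{f(x)}\sum_qT_q(x)$, so by H\"older's inequality
\begin{equation}\label{holder}
(\mathcal E/Q)^m\lesssim\sum_x|f(x)|\Big|\sum_qT_q(x)\Big|^m.
\end{equation}
For $d<2Q$ and $0<|n|\leq N$, we have $\sum_{q<2Q,\,d\mid q}(q,n)/q\lesssim(d,n)/d$. With (\ref{spread}), this shows that for $x\in B$,
\[\sum_{q:\,d\mid q}|T_q(x)|\lesssim\frac Q{dX^\theta}+\sum_{d'\mid d}\frac{d'}d\sum_{y\equiv x\bmod d'}|f(y)|\lesssim d^{-\kappa}.\]
Summing over the divisors of any positive integer $L\leq N$, we obtain
\begin{equation}\label{gcd}
\sum_q|T_q(x)|\,(q,L)^\kappa\lesssim1.
\end{equation}
In particular $\mathcal E\lesssim Q$.

Expand (\ref{holder}) as a sum over $(q_1,\dots,q_m)$, and put
\[\Delta=\frac{q_1\cdots q_m}{\lcm(q_1,\dots,q_m)}=\prod_j\big(q_j,\lcm(q_1,\dots,q_{j-1})\big),\qquad\Gamma=X^{\kappa/5}.\]
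Applying (\ref{gcd}) to $q_m,\dots,q_1$ in turn, we see that the tuples with $\Delta>\Gamma$ contribute $\lesssim\Gamma^{-\kappa}$.

In the other tuples we expand each factor into its frequencies $a_j/q_j$. We claim that a given fraction modulo $1$, of denominator $q$, arises as $\sum a_j/q_j$ in $\lesssim\Gamma^3$ ways. If the highest power of a prime among the $q_j$ occurs only once, it divides $q$; otherwise it divides $\Delta$. So $\lcm(q_1,\dots,q_m)/q$ divides $\Delta$, and $q_1\cdots q_m$ is a multiple of $q$ not exceeding $\Gamma^2q$. This leaves $\lesssim\Gamma^2$ tuples. For each, there are at most $\Gamma$ choices of the $a_j$, since the map $(a_j)\mapsto\sum a_j/q_j$ on $\prod\Z/q_j\Z$ has kernel of size $\Delta$.

By Cauchy-Schwarz, and the large sieve for $|f|$ with denominators up to $(2Q)^m$, these tuples contribute
\[\lesssim Q^{-m}\mathcal E^{m/2}\big(\Gamma^3(X+Q^{2m})X^{-\theta}\big)^{1/2}\lesssim\Gamma^{3/2}\big((XQ^{-m}+Q^m)X^{-\theta}\big)^{1/2}\ll\Gamma^{3/2}X^{-\kappa/2}=X^{-\kappa/5}.\]
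Here we used $\theta_0\geq2/3$. Altogether $(\mathcal E/Q)^m\lesssim X^{-\kappa^2/5}\leq Q^{-8cm}$. \qed

\subsection{Proof of Lemma \ref{model}}
Let $|f|\leq1_B$, with $B$ as in the definition of $\|\cdot\|_*$. We first show that
\begin{equation}\label{arcs}
\int_{\{\alpha\in[0,1]:\,H_N(\alpha)\leq H\}}|\widehat f(\alpha)|^2\,\mathrm d\alpha\lesssim H^{1-c}N^{2\theta-1}\qquad(1\leq H\leq N^{1/3}).
\end{equation}
The region is covered by the arcs $|\alpha-a/q|\leq T/N$, where $Q\leq q<2Q$, $Q\leq H$ is a power of two, and $T=H/Q$. By Lemma \ref{energy}, applied to $f(x)e(-\beta x)$, each $Q$ contributes $\lesssim HQ^{-8c}N^{2\theta-1}$. This suffices if $Q\geq H^{1/8}$. Otherwise we majorize each arc by a Fej\'er kernel, so that it contributes
\[\ll\frac TN\,|\{(x,y)\in B^2:|x-y|\leq N/T\}|\lesssim T^{1-\theta}N^{2\theta-1}.\]
There are $O(Q^2)$ arcs, and $Q^2T^{1-\theta}\leq H^{7/12}$. This proves (\ref{arcs}).

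Now let $\Theta(n)=\sum_{q\leq Q_0}\sum_a^*\widehat\sigma(a/q)e(an/q)$, and put
\[F(n)=\sum_X\big(\nu_X(n)-w(n/X)\Theta(n)\big),\]
where $X\leq2N$ runs over powers of two. Each $\nu_X$ is supported on $S$, so $\|1_{n>0}\Theta\|_*=\|F\|_*$.

By Poisson summation, the transform of $w(n/X)\Theta(n)$ at $\alpha$ is $\widehat\sigma(a/q)X\widehat w(X(\alpha-a/q))+O(Q_0^2)$, where $a/q$ is the nearest fraction with $q\leq Q_0$. Since $X/H_X(\alpha)\leq2N/H_N(\alpha)$, Lemma \ref{weights} and (\ref{sigma}) give
\[\widehat F(\alpha)\lesssim N^{2/3}Q_0^k\quad\text{if }H_N(\alpha)\leq Q_0,\qquad\widehat F(\alpha)\lesssim\frac N{H_N(\alpha)}+N^{\theta_0}\quad\text{for all }\alpha.\]
Write the sum defining $\|F\|_*$ as $\int_0^1\widehat F(\alpha)\widehat f(-\alpha)\widehat{f'}(\alpha)\,\mathrm d\alpha$. After division by $N^{2\theta}$, the set where $H_N\leq Q_0$, of measure $O(Q_0^2/N)$, contributes $\lesssim N^{-1/6}$. By (\ref{arcs}), the term $N/H_N$ in the range $Q_0<H_N\leq N^{1/3}$ contributes $\lesssim Q_0^{-c}$. By Plancherel's identity, everything else contributes $\lesssim N^{-\kappa}$. Thus
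\begin{equation}\label{theta}
\|1_{n>0}\Theta\|_*\lesssim Q_0^{-c}=R^{-4}.
\end{equation}

It remains to sieve $\Theta$. Let $\upsilon=\prod\upsilon_p$, where $\upsilon_p=\sigma_p$ for $p\mid q_0$, and $\upsilon_p$ is uniform on $\Z_p^\times$ otherwise. Put
\[\omega(n)=\sum_{\substack{d\leq R\\(d,q_0)=1}}\mu^2(d)\prod_{p\mid d}\Big(\frac{1_{p\nmid n}}{s_p}-1\Big),\qquad\text{so that}\qquad\omega\sigma=\sum_{\substack{d\leq R\\(d,q_0)=1}}\mu^2(d)\prod_{p\mid d}(\upsilon_p-\sigma_p)\prod_{p\nmid d}\sigma_p.\]
Only the terms with $d\mid q$ contribute to $\widehat{\omega\sigma}(a/q)$. This coefficient is therefore $O(q^{-1+\epsilon})$, and it equals $\widehat\upsilon(a/q)$ for $q\leq R$.

The frequencies of $\omega$ have denominators at most $R$, and its Fourier coefficients have absolute sum $\lesssim R$. So the coefficient of $\omega\Theta$ at $a/q$ is $\widehat{\omega\sigma}(a/q)$ for $q\leq Q_0/R$, is $\lesssim R^2/q$ in general, and vanishes for $q>Q_0R$. For a suitable constant $C>0$, the function $C1_{\chi(n)=1}\Lambda_{q_0,R}$ also has coefficients $\widehat\upsilon(a/q)$ for $q\leq R$. Its other coefficients are $\lesssim1/q$, and vanish for $q>q_0R$. By (\ref{tail}) and (\ref{theta}),
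\[\|1_{n>0}1_{\chi(n)=1}\Lambda_{q_0,R}\|_*\lesssim R\cdot R^{-4}+R^{-c}+R^2(Q_0/R)^{-c}\ll R^{-c}.\]

Finally, let $d$ be as in the lemma. For $(n,d)=1$ we have
\[\Lambda_{q_0,R}(n)=\sum_{d'\mid d,\ (d',q_0)=1}\frac{\Lambda_{d,R/d'}(n)}{\phi(d')}.\]
By (\ref{tail}), replacing each $R/d'$ by $R$ costs $\lesssim(R/d)^{-c}$. The coefficients $1/\phi(d')$ sum to at least $1$, so the lemma follows. \qed

\appendix

\section{Exponential Sum Estimates: Proof of Lemma \ref{weights}}\label{A}

\subsection{An Asymptotic Formula}
Wu \cite{Wu} proved that a unitary Hecke character $\xi$ of $K$, with analytic conductor $C(\xi)$, satisfies
\[L(1/2,\xi)\ll_{K,\epsilon}C(\xi)^{1/4-(1-2\vartheta)/16+\epsilon},\]
where $\vartheta$ is any bound toward the Ramanujan conjecture for $\mathrm{GL}_2$ over $K$. By \cite{BB} we may take $\vartheta=7/64$, giving the exponent $\delta=103/512$. Let $\rho>0$ be the residue of $\sum r(n)n^{-s}$ at $s=1$. We claim that, with $H=q(1+X|\beta|)$,
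\begin{equation}\label{asym}
\sum_nr(n)w(n/X)e(-(a/q+\beta)n)=\rho\,\widehat\sigma(a/q)X\widehat w(X\beta)+O(X^{1/2}H^{k\delta+1/2+\epsilon}).
\end{equation}

Put $q'=\lcm(q,q_0)$. Write $n=n_1n_2$, where every prime factor of $n_1$ divides $q'$ and $(n_2,q')=1$. Expand $e(-an_1n_2/q)=\sum_\xi\gamma(n_1,\xi)\xi(n_2)$ in Dirichlet characters modulo $q'$. By Plancherel's identity, $\sum_\xi|\gamma(n_1,\xi)|\leq\sqrt{q'}$. We have
\[\sum_n\frac{r(n)e(-an/q)}{n^s}=\sum_{n_1}\frac{r(n_1)}{n_1^s}\sum_\xi\gamma(n_1,\xi)L_{q'}(s,\xi\circ\Nm),\]
where $L_{q'}$ omits the Euler factors above $q'$. At $s=1/2+iy$ this is $\ll q^{1/2}(q(1+|y|))^{k\delta+\epsilon}$.

A pole occurs, at $s=1$, exactly when $\xi$ belongs to the maximal abelian subfield of $K$, that is, when $\xi$ is induced by a power of $\chi$. The sum of $\gamma(n_1,\xi)$ over these $\xi$ is the mean of $e(-an_1u/q)$ over the units $u$ with $\chi(u)=1$. Each of these $L$-functions has residue $\rho\prod_{p\mid q,\,p\nmid q_0}s_p$. By the definition of $\sigma$, the total residue is $\rho\,\widehat\sigma(a/q)$.

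Let $\widetilde w$ be the Mellin transform of $w(x)e(-X\beta x)$, and let $T=1+X|\beta|$. Plancherel's identity, applied to derivatives, gives $\int|\widetilde w(1/2+iy)|^2(1+|y|/T)^{2j}\,\mathrm dy\ll_j1$. By Cauchy-Schwarz,
\[\int|\widetilde w(1/2+iy)|(1+|y|)^{k\delta+\epsilon}\,\mathrm dy\ll T^{k\delta+1/2+\epsilon}.\]
Mellin inversion and a shift of the contour to the critical line now yield (\ref{asym}).

\subsection{Cases (i), (ii), and (iv)}
Take $\nu_X(n)=\rho^{-1}r(n)w(n/X)$, so that (\ref{maj}) follows from (\ref{asym}). For (\ref{min}) we use
\begin{equation}\label{typeI}
\sum_{d\leq Y}\min\{X/d,\|\alpha d\|^{-1}\}\ll(X/H_X(\alpha)+Y)\log2Y,
\end{equation}
where $\|\cdot\|$ is the distance to the nearest integer. To see this, write $\alpha=a/q+\beta$ with $(a,q)=1$, $q\leq2Y$, and $|\beta|\leq1/(2qY)$. If $q\nmid d$, then $\|\alpha d\|\geq\|ad/q\|/2$, and these terms total $O(Y\log2Y)$. If $q\mid d$, the term is $\ll X/(d(1+X|\beta|))$.

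In cases (ii) and (iv), $r$ is the Dirichlet convolution of the characters $\chi^0,\dots,\chi^{k-1}$ modulo $q_0$. Split the sum according to which of the $k$ variables is largest, breaking ties by order. The product of the others is at most $(2X)^{1-1/k}$. Sum first over the largest variable, in classes modulo $q_0$, and apply (\ref{typeI}) with $Y=q_0(2X)^{1-1/k}$. This gives (\ref{min}).

In case (i), $r(n)=\sum_{d\mid n}\lambda(d)$, where $\lambda(d)\ll d^\epsilon$ are the coefficients of the dihedral cusp form with $L$-function $\zeta_K/\zeta$. Wilton's bound states that $\sum_{d\leq y}\lambda(d)e(\alpha d)\ll y^{1/2+\epsilon}$ uniformly in $\alpha$; see \cite[Theorem 5.3]{Iw1} for holomorphic forms and \cite[Theorem 8.1]{Iw2} for Maass forms. The terms with $d\leq X^{2/3}$ are covered by (\ref{typeI}). The rest contribute $\ll\sum_{m\leq2X^{1/3}}(X/m)^{1/2+\epsilon}\ll X^{2/3+\epsilon}$.

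\subsection{Case (iii)}
For bounded $X$ we take $\nu_X=0$. Otherwise put $Y=X^{2/k}$, and let $m$ run over the primes of $(2Y,4Y]$ that lie in $S$. By the prime ideal theorem, $\sum_m1/m\gg1/\log X$. Set
\[\nu_X(n)=\Big(\rho\sum_m\frac1m\Big)^{-1}w(n/X)\sum_{m\mid n}r(n/m).\]

Suppose first that $\alpha=a/q+\beta$ with $H\leq2Y$. Then $(m,q)=1$, and $\widehat\sigma(am/q)=\widehat\sigma(a/q)$ because $\sigma$ is invariant under multiplication by units. Apply (\ref{asym}) at scale $X/m$ and frequency $\alpha m$. We obtain the main term of (\ref{maj}), with error
\[\ll X^{1/2+\epsilon}Y^{1/2}H^{k\delta+1/2}.\]
This proves (\ref{maj}), which is trivial for $H>2Y$. The error is also $\ll X^{1/2+2\delta+2/k+\epsilon}\leq X^{1-1/k+\epsilon}$, since $3/k\leq25/256$ for $k\geq31$. So (\ref{min}) holds for these $\alpha$.

For general $\alpha$, choose $a/q$ with $q\leq X/Y$ and $|\alpha-a/q|\leq Y/(qX)$. If $q\leq Y$, then $H\leq2Y$ and we are done. Otherwise, Vinogradov's bilinear estimate \cite[Lemma 13.8]{IK} and partial summation give
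\[\widehat{\nu_X}(\alpha)\ll X^{1+\epsilon}\Big(\frac1q+\frac1Y+\frac YX+\frac qX\Big)^{1/2}\ll X^{1-1/k+\epsilon}.\]
This completes the proof. \qed

\section{From Ideals to Norm Forms: Proof of Theorem \ref{forms}}\label{B}

The nonzero values of $|h_K|$ are the norms of the nonzero principal ideals, so $D(h_K,N)\geq D(S_K,N)$. Equality holds if the class number is one. This applies to $\Q(\sqrt[3]2)$, whose norm form is $x^3+2y^3+4z^3-6xyz$.

In case (ii), $K$ is cyclic and ramified only at $\ell$. By Chevalley's ambiguous class number formula, a generator $\tau$ of the Galois group fixes no nontrivial ideal class. So every class contains $\mathfrak a/\tau\mathfrak a$ for some integral ideal $\mathfrak a$. It then contains the integral ideal $(\Nm\mathfrak a)\mathfrak a/\tau\mathfrak a$, of norm $(\Nm\mathfrak a)^k$. Multiplying by rational integers, we find one $m$ such that every class contains an integral ideal of norm $m^k$. Hence every element of $m^kS_K$ is the norm of a principal ideal. Splitting into classes modulo $m^k$ gives $D(h_K,N)\leq m^kD(S_K,N)$.

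In case (iii), the proof of Theorem \ref{upper} used only three facts about $S$: it is closed under multiplication, it contains the $k$th powers, and it satisfies Lemma \ref{weights}. The first two hold for the norms of principal ideals. For the third, count only principal ideals in (\ref{asym}), detecting them with the characters $\eta$ of the class group.

The $L$-functions that arise are those of $\eta\cdot(\xi\circ\Nm)$, to which Wu's bound applies as before. If such a character is trivial, then $\xi\circ\Nm$ is unramified. Since the discriminant is squarefree and $k\geq3$, every rational prime has an unramified prime above it, and the local norm there is surjective on units. So $\xi$ is principal, and then $\eta$ is trivial. Thus (\ref{asym}) holds with the same $\sigma$, and with $\rho$ divided by the class number. The rest of Appendix \ref{A} goes through with $m$ running over the primes that are norms of principal ideals, which have positive density. \qed

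\begin{thebibliography}{99}
\bibitem{ALWZ} R. Alweiss, S. Lovett, K. Wu, J. Zhang, \textit{Improved bounds for the sunflower lemma}, Ann. of Math. 194 (2021).
\bibitem{BB} V. Blomer, F. Brumley, \textit{On the Ramanujan conjecture over number fields}, Ann. of Math. 174 (2011).
\bibitem{BM} T. Bloom, J. Maynard, \textit{A new upper bound for sets with no square differences}, Compos. Math. 158 (2022).
\bibitem{DR} J. Doyle, A. Rice, \textit{Multivariate polynomial values in difference sets}, Discrete Anal. 2021:11.
\bibitem{FL} S. Fan, A. Lott, \textit{The van der Corput property for sums of two squares}, arXiv:2606.29185.
\bibitem{Furst} H. Furstenberg, \textit{Ergodic behavior of diagonal measures and a theorem of Szemer\'edi on arithmetic progressions}, J. Analyse Math. 31 (1977).
\bibitem{Green} B. Green, \textit{On S\'ark\"ozy's theorem for shifted primes}, J. Amer. Math. Soc. 37 (2024).
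\bibitem{GS} B. Green, M. Sawhney, \textit{New bounds for the Furstenberg-S\'ark\"ozy theorem}, arXiv:2411.17448.
\bibitem{Hoe} W. Hoeffding, \textit{Probability inequalities for sums of bounded random variables}, J. Amer. Statist. Assoc. 58 (1963).
\bibitem{Iw1} H. Iwaniec, \textit{Topics in Classical Automorphic Forms}, Amer. Math. Soc., 1997.
\bibitem{Iw2} H. Iwaniec, \textit{Spectral Methods of Automorphic Forms}, 2nd ed., Amer. Math. Soc., 2002.
\bibitem{IK} H. Iwaniec, E. Kowalski, \textit{Analytic Number Theory}, Amer. Math. Soc., 2004.
\bibitem{Kra} D. Krachun, \textit{Square-difference-free sets beyond the three-quarter barrier}, arXiv:2608.01325.
\bibitem{OA1} OpenAI, \textit{A power saving for square-difference-free sets}, preprint (2026), github.com/openai/math.
\bibitem{OA2} OpenAI, \textit{A power saving for intersective polynomial differences with an exponent depending only on the degree} and \textit{A power saving for polynomial differences at prime arguments}, preprints (2026), github.com/openai/math.
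\bibitem{PSS} J. Pintz, W. Steiger, E. Szemer\'edi, \textit{On sets of natural numbers whose difference set contains no squares}, J. London Math. Soc. 37 (1988).
\bibitem{Rice} A. Rice, \textit{S\'ark\"ozy's theorem for $\mathcal P$-intersective polynomials}, Acta Arith. 157 (2013).
\bibitem{RiceB} A. Rice, \textit{Binary quadratic forms in difference sets}, in Combinatorial and Additive Number Theory III, Springer, 2020.
\bibitem{Rio} E. Rio, \textit{Moment inequalities for sums of dependent random variables under projective conditions}, J. Theoret. Probab. 22 (2009).
\bibitem{Ruzsa} I. Ruzsa, \textit{Difference sets without squares}, Period. Math. Hungar. 15 (1984).
\bibitem{Sark} A. S\'ark\"ozy, \textit{On difference sets of sequences of integers I}, Acta Math. Acad. Sci. Hungar. 31 (1978).
\bibitem{Wu} H. Wu, \textit{Burgess-like subconvexity for $\mathrm{GL}_1$}, Compos. Math. 155 (2019).
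\bibitem{You} K. Younis, \textit{Lower bounds in the polynomial Szemer\'edi theorem}, arXiv:1908.06058.
\end{thebibliography}

\end{document}
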